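\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Supp}{\operatorname{Supp}}
\renewcommand{\phi}{\varphi}

\title{Diophantine subsets of complex function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Diophantine sets, Koll\'ar's conjecture, Hilbert's tenth problem, Pell's equation, rationally connected varieties, Mori fibre spaces, superelliptic Lie algebras, bracket width}

\begin{document}

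\begin{abstract}
Let $F$ be the function field of a complex curve, and let $D\subseteq F$ be the projection of the set of $F$-points of an $n$-dimensional algebraic set. We show that either $F\setminus D$ is finite, or $D$ meets the Riemann--Roch space of every effective divisor of degree $d$ in a set of dimension at most $(1-\eps)d+n$, where $\eps>0$ depends only on $n$. This proves Koll\'ar's conjecture that a Diophantine subset of $\C(t)$ containing the general polynomials of arbitrarily large degree is cofinite. It follows that the valuation ring of a point is never Diophantine in $F$. A similar count of parameters determines the bracket width of the Lie algebra of vector fields on every smooth complex affine curve.
\end{abstract}
\maketitle

\section{Introduction}

Varieties are irreducible, and they are defined over $\C$ unless another field is named. We fix a smooth projective curve $X$ of genus $g$ and put $F=\C(X)$. For an effective divisor $E$ of degree $d$ on $X$, we write $L(E)\subset F$ for the space of functions with poles bounded by $E$, so that
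\begin{equation}\label{RR}
d+1-g\le \dim L(E)\le d+1 .
\end{equation}
The main example is $F=\C(t)$ and $E=d\cdot\infty$, where $L(E)$ consists of the polynomials of degree at most $d$. A subset of a variety is called \emph{meagre} if it lies in a countable union of proper Zariski closed subsets. No complex variety is meagre in itself.

A set $D\subseteq F^r$ is \emph{Diophantine} if it is the set of parameters $(P_1,\dots,P_r)$ for which a fixed system of polynomial equations over $F$ has a solution in $F$. These sets come from Hilbert's tenth problem. Denef \cite{De} used a Pell equation to prove that this problem is unsolvable over $\C[t]$, and an elliptic curve to do the same over $\mathbb R(t)$. Kim and Roush \cite{KR} treated $\C(t_1,t_2)$. The case of $\C(t)$ is open. Denef's method would settle it if the valuation ring $\C[t]_{(t)}$ were Diophantine, and whether this is so is an old question; see the survey \cite{PZ}. For recent work on the full first-order theory of $\C(t)$, see \cite{DF,Sc}.

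Koll\'ar \cite{Ko2} studied Diophantine sets through the algebraic families of their elements, and proved that $\C[t]$ is not Diophantine in $\C(t)$. His theorem produces elements of $D$ with moving poles, so it does not exclude sets as large as a valuation ring. In the same paper he proposed a much stronger statement.

\begin{conjecture}[Koll\'ar]
Suppose that $D\subseteq\C(t)$ is Diophantine and that, for infinitely many $d$, it contains a nonempty Zariski open subset of the space of polynomials of degree at most $d$. Then $\C(t)\setminus D$ is finite.
\end{conjecture}

More non-Diophantine sets can be found in \cite{GPP}. The closest geometric result is that of Graber, Harris, Mazur and Starr \cite{GHMS}: a proper morphism with a section over every curve in the base has a \emph{pseudo-section}, that is, a subvariety dominating the base with rationally connected general fibre. Their test curves are not confined to one function field, as the graphs of elements of $F$ are. For families of abelian varieties, Graber and Starr \cite{GS} showed that rational test curves suffice.

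In this paper we prove Koll\'ar's conjecture. Our degree count loosely resembles the method of Cox, Guo, Lu and Zhao \cite{CGLZ} for the superelliptic rings $\C[t^{\pm1},\sqrt[m]{P}]$. They solve the Pell equations $f^2-g^2P=t^k$ for whole classes of parameters $P$, with no bound on the size of the solutions, by comparing degrees at the places at infinity. They also compute the dimension of the cokernel of a derivation by counting degrees. We work with a whole family of solutions of an arbitrary system. The degree at a place at infinity becomes a divisor on the variety swept out by the family, and the tangent vectors to the family become derivations, whose number is bounded by a degree. The difficulty is that this variety changes with $\deg P$. Every estimate must therefore depend on its dimension alone, and for this we use the minimal model program.

The second section sets up families of solutions and carries out the degree count, in Lemma~\ref{count}.

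In the third section we prove the uniform geometric statement, Theorem~\ref{product}. A fibration over $X\times\PP^r$ with non-uniruled fibres is birationally a product with $\PP^r$, unless a certain adjoint divisor is pseudo-effective. The proof depends on the theorems of Birkar, Cascini, Hacon and McKernan \cite{BCHM} and of Hacon, McKernan and Xu \cite{HMX}.

The fourth section contains our main result, Theorem~\ref{main}. It is a dichotomy for Diophantine subsets of $F^r$, valid for every $X$ and every $r$. Koll\'ar's conjecture follows in Corollary~\ref{kollar}, where a single large $d$ is enough. Corollaries~\ref{sets} and \ref{maps} show that valuation rings of points, the set of nonconstant functions, the set of nonsquares and the graphs of nonzero derivations are not Diophantine.

The last section returns to the Lie algebras of \cite{CGLZ}, and more generally to $\Der(R)$ for the coordinate ring $R$ of a smooth affine curve. Dubouloz, Kunyavski\u\i\ and Regeta \cite{DKR} found elements that are not brackets when the curve is nonrational and has trivial tangent bundle and one place at infinity. Makedonskyi and Regeta \cite{MR} conjectured that the bracket width is two for every nonrational smooth affine plane curve. Theorem~\ref{width} proves this over $\C$ for all nonrational smooth affine curves, plane or not.

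Our results close the route to Hilbert's tenth problem over $\C(t)$ through a Diophantine valuation ring, but they do not decide that problem. The uncountability of $\C$ is used in an essential way, and we make no claim about $\overline\Q(t)$.

\section{Families of solutions and the places at infinity}

We begin with a lemma of Zariski; see \cite[Lemma 2.45]{KM}.

\begin{lemma}\label{zariski}
Let $V$ be a projective variety, and let $v$ be a discrete valuation of $\C(V)$, trivial on $\C$, whose residue field has transcendence degree $\dim V-1$. Then there is a projective birational morphism $V_1\to V$ such that the centre of $v$ on $V_1$ is a divisor.
\end{lemma}

Let $W\subseteq\A^{r+l}_F$ be a closed algebraic set, where $r\ge1$. Let $p\colon W\to\A^r_F$ be the projection to the first $r$ coordinates, and put
$$D=p(W(F)),\qquad D_E=D\cap L(E)^r .$$
Every Diophantine set has this form. As in \cite{Ko2}, we measure $D$ by the algebraic families it contains: $\dim D_E$ denotes the largest dimension of a constructible subset of the complex vector space $L(E)^r$ that lies in $D$.

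Since $L(E)\subset F$, a morphism $\rho\colon M\to L(E)^r$ of complex varieties induces an $F$-morphism $\rho_F\colon M_F\to\A^r_F$. A \emph{family of solutions} consists of a smooth variety $M$, such a morphism $\rho$, and a rational map $M_F\dashrightarrow W$ over $F$ whose composite with $p$ is $\rho_F$.

\begin{lemma}\label{families}
The set $D_E$ is the union of the sets $\rho(M)$ for countably many families of solutions. If $D_E\ne\emptyset$, then $\dim D_E=\dim\rho(M)$ for one of them.
\end{lemma}

\begin{proof}
Fix $x_0\in X$. Any $l$ elements of $F$ can be written as $a_1/b,\dots,a_l/b$ with $a_i,b\in L(jx_0)$ for some $j\in\N$. For fixed $j$, consider the tuples
$$(P,a_1,\dots,a_l,b)\in L(E)^r\times L(jx_0)^{l+1}$$
such that $b\ne0$ and $(P,a_1/b,\dots,a_l/b)\in W(F)$. After clearing the powers of $b$, the equations of $W$ become polynomial maps into a finite-dimensional subspace of $F$. Hence these tuples form a locally closed set. Divide it into finitely many smooth varieties $M$, and let $\rho$ be the projection to $P$. This gives the first assertion. The second follows because a variety is not meagre in itself.
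\end{proof}

From now on $B=X\times\PP^r$, and $h_\infty=\PP^r\setminus\A^r$ is the hyperplane at infinity. Given a normal projective variety $V$ and a surjective morphism
$$(\tau,\pi)\colon V\to B,$$
we let $\Delta$ be the reduced sum of those components of $\pi^{-1}(h_\infty)$ which dominate $X$. We write $K_{V/X}=K_V-\tau^*K_X$.

\begin{lemma}\label{count}
Let $M$ be a smooth variety and $\rho\colon M\to L(E)^r$ a morphism. Suppose that $\sigma\colon M\times X\dashrightarrow V$ is a dominant rational map with
\begin{equation}\label{lift}
\tau\sigma(m,x)=x,\qquad \pi\sigma(m,x)=\rho(m)(x)\in\A^r
\end{equation}
for general $(m,x)$. After replacing $V$ by a projective birational model over $B$ and $M$ by a nonempty open subset, the following hold.
\begin{itemize}
\item[(a).] $V$ is smooth, $\Delta$ has simple normal crossings, and $\sigma$ is a morphism.
\item[(b).] The curves $C_m=\sigma(\{m\}\times X)$ are disjoint from $\Delta$.
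\item[(c).] $\dim\rho(M)\le -K_{V/X}\cdot C_m+\dim V-1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a). We choose the model with (b) in mind. Regard $\C(V)$ as a subfield of $\C(M\times X)$. For $x\in\Supp E$, let $v_x$ be the restriction to $\C(V)$ of the order of vanishing along $M\times\{x\}$. (When $F=\C(t)$ and $x=\infty$, this is minus the degree in $t$.) It is nontrivial, since it is nontrivial on $F$.

The residue field $\C(M)$ of the divisor $M\times\{x\}$ has transcendence degree at most $\dim M+1-\dim V$ over the residue field of $v_x$, because this number is the transcendence degree of $\C(M\times X)$ over $\C(V)$. So the residue field of $v_x$ has transcendence degree $\dim V-1$.

By Lemma~\ref{zariski} we may assume that the centre of $v_x$ on $V$ is a divisor $Q_x$ for each of the finitely many $x\in\Supp E$. This remains true on every higher model. We may thus also assume that $V$ is smooth and that $\pi^{-1}(h_\infty)$ has simple normal crossings. The indeterminacy locus of $\sigma$ has codimension at least two in $M\times X$, so it does not dominate $M$. We remove its image from $M$.

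(b). If $x\notin\Supp E$, then \eqref{lift} holds at $(m,x)$ for all $m$, so $\pi\sigma(m,x)\notin h_\infty$. If $x\in\Supp E$, then $M\times\{x\}$ dominates $Q_x$. This divisor lies in $\tau^{-1}(x)$, so it is not a component of $\Delta$. Hence $\sigma(m,x)\notin\Delta$ for general $m$, and we shrink $M$ accordingly.

(c). The intersection number does not depend on $m$, so take $m$ general and put $\sigma_m=\sigma(m,\cdot)$. Since $\sigma_m$ is a section of $\tau$, the kernel $\mathcal N$ of $\sigma_m^*T_V\to T_X$ is a vector bundle on $X$ of rank $e=\dim V-1$ and degree $-K_{V/X}\cdot C_m$. Differentiating along a tangent vector to $M$ at $m$ gives a derivation with values in $\OO_X$, that is, a section of $\mathcal N$. We obtain a linear map
$$T_mM\to H^0(X,\mathcal N).$$
By \eqref{lift}, its kernel lies in the kernel of $d\rho$. Thus $\dim\rho(M)\le h^0(X,\mathcal N)$.

As $\sigma$ is dominant, $d\sigma$ is surjective at $(m,x)$ for general $x$. So the global sections of $\mathcal N$ generate it at a general point. There is then an injection $\OO_X^{\,e}\to\mathcal N$, and its cokernel is a torsion sheaf of length $\deg\mathcal N$. Therefore $h^0(X,\mathcal N)\le e+\deg\mathcal N$.
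\end{proof}

\section{Fibrations over $X\times\PP^r$}

We use the terminology of \cite{KM}; in particular, klt and lc stand for Kawamata log terminal and log canonical. The next lemma collects four known results.

\begin{lemma}\label{known}
In {\rm(a)} and {\rm(b)}, let $V$ be a smooth projective variety, $\tau\colon V\to X$ a surjective morphism with connected fibres, and $\Lambda$ an effective $\Q$-divisor with $(V,\Lambda)$ klt. In {\rm(c)} and {\rm(d)}, let $G$ be a normal projective variety of positive dimension and $\Gamma$ an effective $\Q$-divisor on $G$.
\begin{itemize}
\item[(a).] Suppose that $K_V+\Lambda$ is not pseudo-effective on the generic fibre of $\tau$. Then there is a birational map $V\dashrightarrow V'$ over $X$, whose inverse contracts no divisor, such that $V'$ is projective and $\Q$-factorial and $(V',\Lambda')$ is klt, where $\Lambda'$ is the push-forward of $\Lambda$. Moreover there is a surjective morphism $V'\to Z$ over $X$, with connected fibres of positive dimension and relative Picard number one, such that $-(K_{V'}+\Lambda')$ is ample over $Z$.
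\item[(b).] If $K_V+\Lambda$ is pseudo-effective on the generic fibre of $\tau$, then $K_{V/X}+\Lambda$ is pseudo-effective.
\item[(c).] Let $Y_0\not\subseteq\Supp\Gamma$ be a prime divisor with normalization $Y$, and suppose that $K_G+Y_0+\Gamma$ is $\Q$-Cartier. Then $(K_G+Y_0+\Gamma)|_Y\sim_\Q K_Y+\Gamma_Y$ for an effective $\Q$-divisor $\Gamma_Y$.
\item[(d).] If $-(K_G+\Gamma)$ is $\Q$-Cartier and ample, then $G$ is uniruled.
\end{itemize}
\end{lemma}

Part (a) is \cite[Corollary 1.3.3]{BCHM}. Part (b) is a standard consequence of the weak positivity theorem of Viehweg and Campana; see \cite[Theorem 4.13]{Ca} or \cite[Theorem 1.1]{Fu}. Indeed, after adding a small general ample $\Q$-divisor to $\Lambda$, the sheaf $\tau_*\OO_V(j(K_{V/X}+\Lambda))$ is nonzero for sufficiently divisible $j$, and it is nef by that theorem; one then lets the ample divisor tend to zero. Part (c) is the effectivity of the different \cite[Section 4.1]{Ko3}. Part (d) is the criterion of Miyaoka and Mori \cite{MM}, \cite[II.5.8]{Ko1}, applied to general complete intersection curves, which lie in the smooth locus of $G$.

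\begin{lemma}\label{acc}
For each $n\in\N$ there is a rational number $\eps=\eps(n)\in(0,1)$ with the following properties. Let $Y$ be a normal projective variety of dimension at most $n+1$, and let $\Theta$ be a reduced divisor on $Y$.
\begin{itemize}
\item[(a).] If $Y$ is $\Q$-factorial and $(Y,(1-\eps)\Theta)$ is lc, then $(Y,\Theta)$ is lc.
\item[(b).] If $\Theta\ne0$, there is no $\lambda\in(1-\eps,1)$ such that $(Y,\lambda\Theta)$ is lc and $K_Y+\lambda\Theta\equiv0$.
\end{itemize}
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{HMX}, the log canonical thresholds of reduced $\Q$-Cartier divisors on lc varieties of a fixed dimension satisfy the ascending chain condition. They cannot accumulate to $1$ from below, so (a) holds for all small $\eps$.

By \cite[Theorem 1.5]{HMX}, if $I\subseteq[0,1]$ satisfies the descending chain condition, then only finitely many numbers occur as coefficients in projective lc pairs of a fixed dimension whose coefficients lie in $I$ and whose log canonical divisor is numerically trivial. If (b) failed for every $\eps$, a strictly increasing sequence of values of $\lambda$ would form a set $I$ contradicting this.
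\end{proof}

From now on $\eps(n)$ denotes this constant. The way we shall use it on a Mori fibre space is known from work on the non-vanishing conjecture \cite{DHP,Go}.

Let $\psi\colon G\dashrightarrow\PP^r$ be a rational map from a normal projective variety, and let $\psi(G)$ denote the closure of its image. For a general hyperplane $h$, write $\psi^*h$ for the closure of the pull-back of $h$ to the domain of $\psi$. We say that a $\Q$-Cartier $\Q$-divisor $H$ \emph{bounds} $\psi$ if
\begin{equation}\label{bounds}
H\sim_\Q\psi^*h+N\quad\text{for some $\Q$-divisor } N\ge0 .
\end{equation}

This property passes to subvarieties. Let $Y$ be the normalization of a subvariety that meets the domain of $\psi$ and does not lie in $\Supp N$. For general $h$, the $\Q$-Cartier divisor $\psi^*h+N$ pulls back to an effective divisor on $Y$. No component of $(\psi|_Y)^*h$ maps into $\Supp N$ or into the indeterminacy locus of $\psi$, so the pull-back is at least $(\psi|_Y)^*h$. Hence $H|_Y$ bounds $\psi|_Y$.

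The following lemma is in the spirit of the Kobayashi--Ochiai characterization of projective space.

\begin{lemma}\label{linear}
Let $G$ be a normal projective variety of positive dimension, let $\psi\colon G\dashrightarrow\PP^r$ be a rational map, and put $s=\dim\psi(G)$. Suppose that $H$ is nef and bounds $\psi$, and that
$$-(K_G+\Gamma+qH)$$
is $\Q$-Cartier and ample for some $\Q$-divisor $\Gamma\ge0$ and some integer $q\ge s$.
\begin{itemize}
\item[(a).] If $\dim G>s$, the union of the rational curves contracted by $\psi$ is not meagre in $G$.
\item[(b).] If $\dim G=s$, then $q=s$ and $\psi$ is birational onto a linear subspace.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $\dim G$.

\smallskip\noindent{\bf Case 1:} $s=0$. As $H$ is nef, $-(K_G+\Gamma)$ is ample. So $G$ is uniruled by Lemma~\ref{known}(d), and (a) holds.

\smallskip\noindent{\bf Case 2:} $s=\dim G=1$. Here
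$$0>\deg(K_G+\Gamma+qH)\ge-2+q\deg\psi^*h .$$
Thus $q=\deg\psi^*h=1$, and (b) holds.

\smallskip\noindent{\bf Case 3:} $s\ge1$ and $\dim G\ge2$. Take $N$ as in \eqref{bounds}. For general $h$, the divisor $\psi^*h$ is nonzero and reduced, and it has no component in $\Supp(\Gamma+N)$. Let $Y$ be the normalization of one of its components. Lemma~\ref{known}(c), applied to $K_G+\psi^*h+N+\Gamma$, gives
$$(K_G+\Gamma+qH)|_Y\sim_\Q K_Y+\Gamma_Y+(q-1)H|_Y,\qquad\Gamma_Y\ge0 .$$
The divisor $H|_Y$ is nef and bounds $\psi|_Y$, and $\dim\psi(Y)\le s-1\le q-1$. So the induction hypothesis applies to $Y$, with $q-1$ in place of $q$.

Suppose that $\dim G>s$. Let $\mathcal B$ be a countable union of proper closed subsets of $G$ which contains the indeterminacy locus of $\psi$. For very general $h$, the preimage of $\mathcal B$ is meagre in $Y$. Since $\dim Y>\dim\psi(Y)$, some rational curve contracted by $\psi|_Y$ has a point outside this preimage. Its image in $G$ is a contracted rational curve not contained in $\mathcal B$. This proves (a).

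Suppose that $\dim G=s$. Then $s\ge2$, and $\psi^*h$ is irreducible by Bertini's theorem. So $\psi|_Y$ maps onto the general hyperplane section of $\psi(G)$, with the same degree as $\psi$. By induction, $q-1=s-1$, this degree is one, and the hyperplane section is linear. This proves (b).
\end{proof}

We agree that a point is rationally connected and is not uniruled.

\begin{theorem}\label{product}
Let $V$ be a smooth projective variety of dimension at most $n+1$, and let $(\tau,\pi)\colon V\to B$ be surjective. Suppose that $\tau$ has connected fibres, that $\Delta$ has simple normal crossings, and that no component of a general fibre of $V\to B$ is uniruled. Put $H=\pi^*h$ and $\eps=\eps(n)$. Then at least one of the following holds.
\begin{itemize}
\item[(a).] The divisor $K_{V/X}+(1-\eps)(\Delta+rH)$ is pseudo-effective.
\item[(b).] There is a variety $Z$ over $X$ such that $V$ is birational over $B$ to $Z\times\PP^r$.
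\end{itemize}
\end{theorem}

\begin{proof}
Let $A\sim rH$ be the pull-back of a general hypersurface of degree $r$ in $\PP^r$. By Bertini's theorem, $\Theta=\Delta+A$ is reduced with simple normal crossings, so $(V,(1-\eps)\Theta)$ is klt.

Assume that (a) fails. By Lemma~\ref{known}(b), we may apply Lemma~\ref{known}(a) to $\Lambda=(1-\eps)\Theta$. We obtain $V\dashrightarrow V'\to Z$ over $X$. Push-forwards of divisors to $V'$ are marked with a prime. Let $G$ be a very general fibre of $V'\to Z$, and let $\ell$ be a curve in $G$. The variety $G$ is normal, $K_G=K_{V'}|_G$, and $G$ lies over one general point of $X$.

Since the relative Picard number is one, every effective divisor on $V'$ has nonnegative degree on $\ell$, and every divisor of positive degree on $\ell$ is ample on $G$. We have
\begin{equation}\label{negative}
(K_{V'}+(1-\eps)\Theta')\cdot\ell<0 .
\end{equation}

\smallskip\noindent{\bf Claim 1.} {\it $(K_{V'}+\Theta')\cdot\ell\le0$.}

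Otherwise, by \eqref{negative}, we have $\Theta'\cdot\ell>0$, and $(K_{V'}+\lambda\Theta')\cdot\ell=0$ for some rational $\lambda\in(1-\eps,1)$. The pair $(V',\Theta')$ is lc by Lemma~\ref{acc}(a). As $G$ is general, $\Theta'|_G$ is reduced and $(G,\lambda\Theta'|_G)$ is lc. But $\Theta'|_G\ne0$ and $K_G+\lambda\Theta'|_G\equiv0$, contrary to Lemma~\ref{acc}(b).

\smallskip\noindent{\bf Claim 2.} {\it $(K_{V'}+rH')\cdot\ell<0$.}

If $H'\cdot\ell=0$, this follows from \eqref{negative}. Suppose that $H'\cdot\ell>0$. The divisor $H'$ is linearly equivalent to the push-forward of $\pi^*h_\infty$. Each component of the latter either is a component of $\Delta'$, or lies over a point of $X$ and so misses $G$. Hence $\Delta'\cdot\ell>0$. By Claim 1,
$$(K_{V'}+rH')\cdot\ell=(K_{V'}+\Theta')\cdot\ell-\Delta'\cdot\ell<0 .$$

\smallskip\noindent{\bf Claim 3.} {\it The map $\psi\colon G\dashrightarrow\PP^r$ induced by $\pi$ is birational.}

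Since $V'\dashrightarrow V$ contracts no divisor, $H'$ bounds the map $V'\dashrightarrow\PP^r$, with $N=0$. So $H'|_G$ bounds $\psi$, and it is nef. By Claim 2, Lemma~\ref{linear} applies with $\Gamma=0$ and $q=r$.

The rational curves in the fibres of $V\to B$ form countably many algebraic families. None of them sweeps out a dense subset of $V$, by the hypothesis on the fibres. So their union is meagre in $V$, and the same is true in the birational model $V'$. As $G$ is very general and lies over a point of $X$, the rational curves contracted by $\psi$ form a meagre subset of $G$. Lemma~\ref{linear}(a) now shows that $\dim G=\dim\psi(G)$. By Lemma~\ref{linear}(b), this dimension is $r$ and $\psi$ is birational.

\smallskip
The rational map $V'\dashrightarrow Z\times\PP^r$ commutes with the maps to $B$. By Claim 3 it is birational on a very general fibre over $Z$. Hence it is birational, and (b) holds.
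\end{proof}

\section{Diophantine subsets of $F^r$}

We need two facts about rationally connected varieties. Both rest on the theorem of Graber, Harris and Starr \cite{GHS}. For the density in (a), due to Koll\'ar, Miyaoka and Mori, see \cite[IV.6.10]{Ko1}. Part (b) is the relative maximal rationally connected fibration \cite[IV.5]{Ko1}, formed over the Stein factorization.

\begin{lemma}\label{rc}
\begin{itemize}
\item[(a).] A smooth projective geometrically rationally connected variety over $F$ has a Zariski dense set of $F$-points.
\item[(b).] A surjective morphism $\mathcal W\to B$ of smooth projective varieties factors as a dominant rational map $\mathcal W\dashrightarrow V$ followed by a morphism $V\to B$, with $V$ smooth and projective, so that the following hold. The general fibre of the first map is birational to a smooth projective rationally connected variety, and no component of a general fibre of the second is uniruled.
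\end{itemize}
\end{lemma}

Let $W$, $p$ and $D$ be as in Section 2. Adapting the term of \cite{GHMS}, we call a locally closed $F$-subvariety $\Sigma\subseteq W$ a \emph{pseudo-section} over a nonempty open set $U\subseteq\A^r_F$ if $p\colon\Sigma\to U$ is smooth and surjective, and each of its fibres is an open subset of a smooth projective geometrically rationally connected variety.

\begin{theorem}\label{main}
Suppose that $\dim W\le n$, and put $\eps=\eps(n)$. Then exactly one of the following holds.
\begin{itemize}
\item[(a).] $W$ has a pseudo-section over some nonempty open set $U\subseteq\A^r_F$. In this case $U(F)\subseteq D$.
\item[(b).] For every effective divisor $E$ on $X$,
$$\dim D_E\le(r-\eps)\deg E+n .$$
\end{itemize}
\end{theorem}

\begin{proof}
We first make a remark. Let $Y\subseteq\A^r_F$ be closed of dimension $s$. A general linear projection $\A^r_F\to\A^s_F$ with complex coefficients is finite on $Y$, and it maps $L(E)^r$ to $L(E)^s$. Hence
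\begin{equation}\label{degenerate}
\dim\big(Y(F)\cap L(E)^r\big)\le s\dim L(E).
\end{equation}

Suppose that there is a pseudo-section over $U$. Then $U(F)\subseteq D$ by Lemma~\ref{rc}(a). Applying \eqref{degenerate} to the complement of $U$, we get $\dim D_E=r\dim L(E)$. By \eqref{RR}, the inequality in (b) fails when $\deg E$ is large.

Conversely, suppose that (b) fails. By Lemma~\ref{families}, there are an effective divisor $E$, of degree $d$ say, and a family of solutions with
\begin{equation}\label{large}
\dim\rho(M)>(r-\eps)d+n .
\end{equation}
Let $W_0\subseteq W$ be the closure of the image of $M_F$. It is a geometrically irreducible $F$-variety of dimension at most $n$.

\smallskip\noindent{\bf Claim 1.} {\it $p(W_0)$ is dense in $\A^r_F$.}

Otherwise its closure has dimension $s\le\min\{r-1,n\}$. Then \eqref{degenerate} and \eqref{RR} give $\dim\rho(M)\le s(d+1)\le(r-1)d+n$, contrary to \eqref{large}.

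\smallskip
By Claim 1 there is a smooth projective complex variety $\mathcal W$, with function field $F(W_0)$, on which $p$ induces a surjective morphism $\mathcal W\to B$. Let $\mathcal W\dashrightarrow V\to B$ be the factorization of Lemma~\ref{rc}(b). Then $\dim V\le n+1$.

\smallskip\noindent{\bf Claim 2.} {\it $V$ is birational over $B$ to $Z\times\PP^r$, for some variety $Z$ over $X$.}

The family of solutions gives a dominant rational map $\sigma\colon M\times X\dashrightarrow V$ satisfying \eqref{lift}. Since $F$ is algebraically closed in $\C(M\times X)$, the fibres of $V\to X$ are connected. Replace $V$ and $M$ as in Lemma~\ref{count}. This changes neither $\dim\rho(M)$ nor the properties in Lemma~\ref{rc}(b). So Theorem~\ref{product} applies, and we only have to exclude its alternative (a).

The curves $C_m$ sweep out a dense subset of $V$, so they have nonnegative degree on every pseudo-effective divisor. We have $\Delta\cdot C_m=0$ by Lemma~\ref{count}(b). We also have $H\cdot C_m\le d$, because $C_m$ maps to $\PP^r$ by the sections $1,\rho_1(m),\dots,\rho_r(m)$ of $\OO_X(E)$. Alternative (a) would therefore give
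$$-K_{V/X}\cdot C_m\le(1-\eps)rd\le(r-\eps)d .$$
Together with Lemma~\ref{count}(c), this contradicts \eqref{large}.

\smallskip
Now pass to generic fibres over $X$. By Claim 2 we have a dominant rational map
$$W_0\dashrightarrow Z_F\times\A^r_F$$
over $\A^r_F$, whose generic fibre has a smooth projective geometrically rationally connected model. Spread this model out. We obtain a nonempty open set $O\subseteq Z_F\times\A^r_F$, a smooth projective morphism $\widetilde W\to O$ with geometrically rationally connected fibres, and an open set $W^\circ\subseteq\widetilde W$ that is identified with an open subset of $W_0$. After shrinking $O$, the map $W^\circ\to O$ is surjective.

The set $Z_F(F)$ is dense in $Z_F$, because $M_F$ dominates $Z_F$ and $M(\C)$ is dense in $M_F$. Choose $z\in Z_F(F)$ such that $U=O\cap(\{z\}\times\A^r_F)$ is nonempty, and view $U$ as an open subset of $\A^r_F$. The preimage of $U$ in $W^\circ$ is a pseudo-section. Thus (a) holds.
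\end{proof}

For $F=\C(t)$ and $E=d\cdot\infty$, the next statement contains Koll\'ar's conjecture.

\begin{corollary}\label{kollar}
Let $D=p(W(F))\subseteq F$, where $\dim W\le n$. Suppose that $D\cap L(E)$ is not meagre in $L(E)$ for one effective divisor $E$ with
$$\deg E\ge (n+g)/\eps(n).$$
Then $F\setminus D$ is finite.
\end{corollary}

\begin{proof}
Put $d=\deg E$ and $\eps=\eps(n)$. One of the constructible sets in Lemma~\ref{families} must be dense in $L(E)$. So
$$\dim D_E=\dim L(E)\ge d+1-g>(1-\eps)d+n .$$
By Theorem~\ref{main}, $D$ contains $U(F)$ for a nonempty open set $U\subseteq\A^1_F$, and the complement of such a set is finite.
\end{proof}

\vskip5pt\noindent{\bf Example 1.} Consider the Pell equation $x^2-Py^2=1$ with $y\ne0$. When $P$ is a polynomial of odd degree it has no solution in $\C[t]$, which is the parity argument used in \cite{CGLZ}. Over $\C(t)$ it has the pseudo-section $x=(1+P)/(1-P)$, $y=2/(1-P)$. By Corollary~\ref{kollar}, no other system over $\C(t)$ detects parity either: a system that is solvable for all polynomials $P$ of even degree is solvable for all but finitely many $P\in\C(t)$.

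\vskip5pt\noindent{\bf Example 2.} Let $D=\{x^2+y^3\mid x,y\in\C(t)\}$, so that $n=2$. The general fibre of $p$ has genus one. A pseudo-section would thus give a solution of $x^2+y^3=u$ in $F(u)$, with $u$ transcendental. There is none, since the corresponding rational elliptic surface has a fibre of type $II^*$ and hence a trivial Mordell--Weil group. So Theorem~\ref{main}(b) holds.

Now let $x,y$ run over the polynomials of degrees $3j$ and $2j$. The differential $2x\dot x+3y^2\dot y$ is injective when $x$ and $y$ are coprime, since $y^2\mid\dot x$ forces $\dot x=0$. Hence $\dim D_{d\cdot\infty}\ge\frac56d+2$ for $d=6j$. In particular, for $n=2$ the constant $\eps$ cannot exceed $\frac16$.

\begin{corollary}\label{sets}
\begin{itemize}
\item[(a).] A $\C$-subalgebra $R\ne F$ with field of fractions $F$ is not Diophantine. In particular, for $x\in X$ neither the valuation ring $\OO_{X,x}$ nor its maximal ideal is Diophantine.
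\item[(b).] If $D\subseteq F$ and $F\setminus D$ are both Diophantine, then one of them is finite.
\item[(c).] The set $F\setminus\C$ is not Diophantine. For $m\ge2$, neither is the set of elements that are not $m$-th powers.
\end{itemize}
\end{corollary}

\begin{proof}
(a). Choose a finitely generated subalgebra $R_0\subseteq R$ with field of fractions $F$. Its integral closure is $\OO(X\setminus S)$ for a finite nonempty set $S$, and it is a finite $R_0$-module. So there is $c\in F^*$ with $L(dx)\subseteq c^{-1}R$ for all $x\in S$ and all $d\in\N$. If $R$ were Diophantine, then so would be $c^{-1}R$, and it would be cofinite by Corollary~\ref{kollar}. A proper subspace of $F$ is not cofinite. Finally, the maximal ideal of $\OO_{X,x}$ is $z\OO_{X,x}$ for a local parameter $z$.

(b). Take $E$ of degree large enough for both sets. They cannot both meet $L(E)$ in a meagre set, so Corollary~\ref{kollar} applies to one of them.

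(c). The $m$-th powers form a Diophantine set. So does $\C$: it is the set of first coordinates of the $F$-points of an affine Fermat curve of genus greater than $g$. Both sets are infinite with infinite complement, so (b) applies.
\end{proof}

\begin{corollary}\label{maps}
If the graph of a map $\phi\colon F^r\to F$ is Diophantine, then $\phi$ agrees on $U(F)$ with a regular function on some nonempty open set $U\subseteq\A^r_F$. In particular, no nonzero $\C$-linear derivation of $F$ has a Diophantine graph.
\end{corollary}

\begin{proof}
Let $W$ define the graph, let $p$ be the projection to the first $r$ coordinates, and let $y$ be the next coordinate. Since $p(W(F))=F^r$, Theorem~\ref{main} gives a pseudo-section $\Sigma\to U$.

For $P\in U(F)$, the function $y$ equals $\phi(P)$ at all $F$-points of the fibre $\Sigma_P$. These are dense by Lemma~\ref{rc}(a), so $y$ is constant on $\Sigma_P$. As $U(F)$ is dense in $U$, the two pull-backs of $y$ to the smooth variety $\Sigma\times_U\Sigma$ coincide. By faithfully flat descent, $y$ comes from a regular function on $U$.

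If $\phi$ is a derivation, this function vanishes at infinitely many constants, so it is zero. Then the additive map $\phi$ vanishes on a cofinite set, and hence everywhere.
\end{proof}

\section{Brackets in the Lie algebras $\Der(R)$}

In this section $S\subset X$ is finite and nonempty, $R=\OO(X\setminus S)$, and $\mathcal L=\Der(R)$. The Lie algebra $\mathcal L$ is simple \cite{Jo}, and the simple superelliptic Lie algebras of \cite{CGLZ} are of this form. Its \emph{bracket width} is the least $w$ such that every element is a sum of $w$ brackets.

It is known that $w=1$ when $g=0$, and that $w\le2$ for plane curves \cite{MR}. For the finiteness of the width in any dimension, see \cite{AR}. The equation $[\xi,\eta]=\zeta$ involves derivatives, so Theorem~\ref{main} does not apply to it. We can still count parameters in the manner of Section 2, and again the orders of the unknowns at infinity drop out.

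\begin{theorem}\label{width}
If $g\ge1$, the bracket width of $\Der(R)$ is two.
\end{theorem}

\begin{proof}
{\bf Claim 1.} {\it The width is at most two.}

The invertible module $\mathcal L$ over the Dedekind domain $R$ has two generators $\xi,\eta$. We may assume that $[\xi,\eta]\ne0$. Indeed, commuting generators are proportional over $\C$, so one of them, say $\xi$, generates, and we can take $\eta=a\xi$ with $a\in R\setminus\C$.

Let $I$ be the largest $R$-submodule of $[\xi,\mathcal L]+[\eta,\mathcal L]$. As $\mathcal L$ has rank one, $\alpha(a)\beta=\beta(a)\alpha$ for all $\alpha,\beta\in\mathcal L$ and $a\in R$. Hence
$$[\xi,a\eta]-[\eta,a\xi]=2a[\xi,\eta],$$
and so $I\ne0$. Let $\theta\in I$. From $a[\xi,\theta]=[\xi,a\theta]-\xi(a)\theta$ we get $[\xi,\theta]\in I$. Then $[a\xi,\theta]=a[\xi,\theta]-\xi(a)\theta\in I$ as well. The same holds for $\eta$. Thus $I$ is an ideal of $\mathcal L$, and $I=\mathcal L$ by simplicity.

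\smallskip\noindent{\bf Claim 2.} {\it Some element of $\mathcal L$ is not a bracket.}

Choose an effective divisor $E$ supported on $S$ such that $e=\deg T_X(E)$ is large. The linear system $|T_X(E)|$ is base point free of dimension $e-g$. So the zero divisor $Z$ of a general $\zeta\in H^0(X,T_X(E))\subset\mathcal L$ consists of $e$ distinct points outside $S$.

Suppose that such a $\zeta$ equals $[\xi,\eta]$, and put $\phi=\eta/\xi\colon X\to\PP^1$. Then
$$\zeta=\xi(\phi)\,\xi=-\eta(1/\phi)\,\eta .$$
A common zero of $\xi$ and $\eta$ outside $S$ would be a multiple zero of $\zeta$, so there is none. It follows that the ramification divisor of $\phi$ is $Z+\sum_{x\in S}(e_x-1)x$, where $e_x$ is the ramification index at $x$.

Fix the numbers $e_x$. Let $\mathcal H\subset\Hom(X,\PP^1)$ be the locally closed set of maps with these indices on $S$ whose ramification divisor outside $S$ is reduced of degree $e$. Fixing the values on $S$ fixes the restriction of a map in $\mathcal H$ to the subscheme $\sum e_xx$. So the tangent space at $\phi$ to a fibre of the evaluation map $\mathcal H\to(\PP^1)^S$ is contained in
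$$H^0\Big(X,\phi^*T_{\PP^1}\big(-\textstyle\sum_{x\in S}e_xx\big)\Big)\simeq H^0\big(X,T_X(Z-S)\big).$$
For $e>4g-4+|S|$ this space has dimension $e-|S|+3-3g$, whatever the $e_x$ are. Therefore $\dim\mathcal H\le e+3-3g$.

The group $PGL_2(\C)$ acts freely on $\mathcal H$ without changing $Z$. So the divisors $Z$ arising from $\mathcal H$ form a constructible set of dimension at most $e-3g$, which is less than $e-g$. There are only countably many choices of the $e_x$. Hence a very general $\zeta\in H^0(X,T_X(E))$ is not a bracket.
\end{proof}

\end{document}
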